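\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Exp}{Exp}

\title{The Sharp Severi Inequality for Singular\\ Subvarieties of Abelian Varieties}
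\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a desingularization of an $n$-dimensional subvariety $V$ of an abelian variety. We prove the sharp inequality $\vol(X)\geq (n+1)!\,\chi(\omega_X)$, in every dimension and codimension, under a local condition on the Gauss map of $V$. The condition allows arbitrary isolated singularities, arbitrary singularities in codimension one, and ordinary multiple points of any multiplicity along smooth subvarieties. We also obtain a Clifford-Severi inequality with optimal constant and a Castelnuovo type bound for projective varieties. The proof combines reduction modulo $p$ with a divisibility property of generalized Wronskians.
\end{abstract}

\section{Introduction and preliminaries}

A basic problem in the geography of irregular varieties is to measure how much volume is forced by the presence of $1$-forms. For a variety of maximal Albanese dimension $n$ the answer is the generalized Severi inequality
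$$\vol(X)\geq 2\,n!\,\chi(\omega_X),$$
due to Pardini for surfaces (\cite{P}) and to Barja and Zhang in general (\cite{B}, \cite{Z}). The factor $2$ comes from double covers of abelian varieties. If the Albanese map is birational one expects much more. Smooth ample divisors in abelian varieties satisfy $\vol(X)=(n+1)!\,\chi(\omega_X)$, and the question is whether they are extremal (see \cite{BPS}, Section 7).

We prove that they are, under a condition on the singularities of the image. Let $a:X\longrightarrow A$ be a map to an abelian variety which is birational onto its image $V$. A prime divisor over $V$ is an {\it $\omega$-divisor} if it appears on the normalized blow-up of the sheaf $a_*\omega_X$. It is a {\it Gauss divisor} if the limits of tangent hyperplanes of $V$ vary in all directions along its general fibre over $V$. A divisor which is not contracted by $a$ has both properties. We call $V$ {\it Gauss regular} if every $\omega$-divisor is a Gauss divisor or lies over an isolated singular point. The precise definitions are in Section 2.

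For a normal birational model $Y\longrightarrow V$, let $M_Y$ be the moving part of $K_Y$ relative to $V$. As in \cite{B}, the continuous rank $h^0_a(L)$ is the minimum of $h^0(L\otimes a^*\alpha)$ for $\alpha\in\widehat A$.

\bigskip
\noindent{\large\bf Main Theorem (Sharp Severi Inequality)}
{\it\smallskip

Let $X$ be a smooth complex projective variety of dimension $n\geq 1$, and let $a:X\longrightarrow A$ be a map to an abelian variety, birational onto its image $V$.
\begin{itemize}
\item[(i)] If $V$ is Gauss regular, then
$$\vol(X)\geq (n+1)!\,\chi(\omega_X).$$
\item[(ii)] Let $Y\longrightarrow V$ be a normal projective birational model on which every prime divisor is both an $\omega$-divisor and a Gauss divisor, and such that $M_Y$ is $\QQ$-Cartier. Then every $\QQ$-Cartier Weil divisor $L$ on $Y$ satisfies
$$n!\,h^0_a(L)\leq\int_0^1\vol(L-uM_Y)\,du.$$
\end{itemize}
Equality holds in (i), and in (ii) for $L=K_V$, when $Y=V$ is a smooth ample divisor.}
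\bigskip

For surfaces, (i) reads $K^2\geq 6\chi$, an inequality conjectured by Reid (\cite{R}). Special cases were proved by Catanese (\cite{C}) and by Mendes Lopes and Pardini (\cite{MLP}). Du and Ling have recently proved it for all surfaces with birational Albanese map, with a sharp extra term in the irregularity (\cite{DL}). They use Noether's formula and the double point formula. In dimension $n\geq 3$ the best bound known to us was $\vol(X)\geq\frac52\,n!\,\chi(\omega_X)$, due to Barja, Pardini and Stoppino (\cite{BPS}).

The main difficulty comes from the divisors of the canonical model which are contracted by $a$. They need not have maximal Albanese dimension, and the covering trick makes no line bundle small on their fibres. Our proof has three ingredients.

\begin{itemize}
\item After projecting to a hypersurface and reducing modulo $p$, the sections of $L$ produce $p^{n+1}h^0(L)$ sections on the $p$-th thickening of the hypersurface. We filter them by their order $t$ along it (Subsection \ref{levels}).
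\item Along a divisor $E$, a section of order $t$ need not vanish as much as we would like. A divisibility property of Wronskians shows that it does so {\it on average}. So the sections which vanish too little are compensated by sections which do not occur at all (Section 3).
\item Pardini's covering trick removes the error terms (Subsection \ref{covering}).
\end{itemize}

Frobenius powers of a hypersurface are also used in recent work on Durfee's inequality; see \cite{LYZ} and the work of Du discussed there. We count sections by leading exponents as in \cite{LM}, and we use the $p$-adic criterion of \cite{SV}.

Here are the main particular cases.

\medskip
\noindent{\bf Corollary A (Isolated singularities)} {\it Let $V$ be an $n$-dimensional subvariety of an abelian variety, with at most isolated singularities, and let $X$ be a desingularization. Then $\vol(X)\geq(n+1)!\,\chi(\omega_X)$.}
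\medskip

Nothing is assumed about the singular points. They need not be normal, $\QQ$-Gorenstein or smoothable.

\medskip
\noindent{\bf Corollary B (Ordinary singularities)} {\it The same inequality holds if every connected component $Z$ of ${\rm Sing}\,V$ of positive dimension satisfies the following conditions.
\begin{itemize}
\item $Z$ is smooth, and the exceptional divisor of ${\rm Bl}_ZV$ is smooth over $Z$.
\item The fibres $\Phi$ of this divisor are all complete intersections in the projectivized normal spaces of $Z$ in $A$, or they all have $\omega_\Phi(1)$ globally generated.
\end{itemize}}

In \cite{B} the constant for a nef line bundle $L\preceq rK_X$ is $\frac{2r}{2r-1}\,n!$. Part (ii) gives the optimal one in our setting.

\medskip
\noindent{\bf Corollary C (Sharp Clifford-Severi inequality)} {\it Let $Y$ and $L$ be as in part (ii) of the Main Theorem, with $M_Y=K_Y$. If $L\preceq rK_Y$ for some $r\geq1$, then
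$$\vol(L)\geq\frac{r^n}{r^{n+1}-(r-1)^{n+1}}\,(n+1)!\,h^0_a(L).$$
The constant is sharp for every $n$ and every rational $r$.}
\medskip

We do not know whether Gauss regularity can be removed from (i) when $n\geq3$. So the question remains open for general non-isolated singularities; see Example \ref{bad} and Remark \ref{open}.

The Main Theorem is the limit of a Castelnuovo type bound which does not involve abelian varieties.

\medskip
\noindent{\bf Theorem D} {\it Let $X$ be smooth and projective of dimension $n\geq1$, let $a:X\longrightarrow\PP^r$ be birational onto its image $V$, and let $H$ be the hyperplane class.
\begin{itemize}
\item[(i)] If $V$ is Gauss regular, then $(n+1)!\,p_g(X)\leq\vol(K_X+(n+2)H)$.
\item[(ii)] If $Y$ and $L$ are as in part (ii) of the Main Theorem, then
$$n!\,h^0(Y,L)\leq\int_0^1\vol\big(L-uM_Y+(1-u)(n+2)H\big)\,du.$$
\end{itemize}}

Section 2 introduces the two kinds of divisors and studies general projections. Section 3 contains the local analysis in characteristic $p$, which is the heart of the proof. Corollaries A, B and C are proved in Section 4, and Theorem D and the Main Theorem in Section 5.

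\bigskip
\noindent{\bf Notations and conventions} We work over $\CC$, except in Section 3 and after the reduction made in Section 5. We write $\vol(X)=\vol(K_X)$ for $X$ smooth, and $D_1\preceq D_2$ if $D_2-D_1$ is pseudoeffective. For a $\QQ$-divisor $D$, the space $H^0(D)$ consists of $0$ and the rational functions $w$ with ${\rm div}(w)+D\geq0$. The unit vectors of $\NN^m$ are $\one_1,\dots,\one_m$, and $|\alpha|=\sum\alpha_i$. For a real number $\beta$ we set $\beta^\pm=\max\{\pm\beta,0\}$.

\section{$\omega$-divisors and Gauss divisors}

Let $a:X\longrightarrow V$ be a desingularization of a projective variety of dimension $n$, and let $\overline V$ be the normalization of $V$. Consider the sheaves
$$\widehat\Omega={\rm Im}(a^*\Omega^1_V\longrightarrow\Omega^1_X),\qquad
\widehat\omega={\rm Im}(a^*a_*\omega_X\longrightarrow\omega_X).$$
At the generic point of a prime divisor $E\subset X$ we write
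$$\det\widehat\Omega=\omega_X(-j(E)E),\qquad\widehat\omega=\omega_X(-\varphi(E)E),\qquad e(E)=j(E)-\varphi(E).$$
The number $j(E)$ is the Mather discrepancy (\cite{dFEI}). It is positive if $E$ is contracted by $a$. Forms on $V$ give sections of $a_*\omega_X$, so $0\leq e(E)\leq j(E)$.

Let $\xi\in E$ be a general point, let $v=a(\xi)$, and let $\Phi$ be the germ at $\xi$ of the fibre of $E\longrightarrow a(E)$.

\begin{definition}
\begin{itemize}
\item[(i)] $E$ is an {\it $\omega$-divisor} if the map from $\Phi$ to projective space given by $(a_*\omega_X\otimes\CC(v))\otimes\cO_\Phi\longrightarrow\widehat\omega_{|\Phi}$ is an immersion at $\xi$.
\item[(ii)] Take $n+1$ general elements of $\mathfrak m_v/\mathfrak m_v^2$. They give a surjection $\cO_\Phi^{n+1}\longrightarrow\widehat\Omega_{|\Phi}$, whose kernel defines a map $\Phi\longrightarrow\PP^n$. We say that $E$ is a {\it Gauss divisor} if this map is an immersion at $\xi$.
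\item[(iii)] An {\it isolated singular point} is an isolated point of the set where $\overline V$ is singular or $\overline V\longrightarrow V$ is ramified.
\item[(iv)] $V$ is {\it Gauss regular} if every $\omega$-divisor, on any desingularization, is a Gauss divisor or is mapped to an isolated singular point.
\end{itemize}
\end{definition}

These notions depend only on the valuation defined by $E$, and they are preserved by finite \'etale base change on $V$. For a normal model $Y\longrightarrow V$ we put
$$M_Y=K_Y-\sum_{E\subset Y}\varphi(E)E.$$

Let $Y_0$ be the normalization of the main component of $\PP(a_*\omega_X)$. Its prime divisors are exactly the $\omega$-divisors, and $\cO(M_{Y_0})$ is the tautological line bundle. If $X$ dominates $Y_0$, this line bundle pulls back to $\widehat\omega$. In particular $h^0(Y_0,M_{Y_0})=p_g(X)$.

\begin{example}\label{bad}
Suppose that $V$ has transversal type $w^2=u^6+v^6$ along a subvariety $Z$. The exceptional divisor $E$ of the weighted blow-up with weights $(1,1,3)$ on $(u,v,w)$ is fibred in curves of genus $2$. The adjoint ideal is $(w,u^2,uv,v^2)$, so $E$ is an $\omega$-divisor. The Gauss map $(u^5:v^5:w)$ is constant on the fibres, so $E$ is not a Gauss divisor. This singularity is allowed only when $Z$ is a point.
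\end{example}

For the rest of this section let $V\subset\PP^r$, with $r\geq n+1$. Let $Y$ be a normal projective model whose prime divisors are all $\omega$-divisors, and let $\cE$ be the finite set of prime divisors of $Y$ with $j(E)>0$. Choose $X$ with a morphism $\pi:X\longrightarrow Y$, such that $\widehat\Omega$ and $\widehat\omega$ are locally free and the members of $\cE$ are smooth on $X$. On $X$ put $J=\sum j(E)E$ and $I=\sum\varphi(E)E$.

Take a general linear projection $V\longrightarrow\PP^{n+1}$, with general affine coordinates $z_0,\dots,z_n$. It is finite and birational onto a hypersurface $f(z)=0$. Put $f_i=\partial f/\partial z_i$. Let $H$ be the pull-back of the hyperplane at infinity. It contains no component of $J$ and avoids the isolated singular points. Define
$$K={\rm div}(dz_1\wedge\dots\wedge dz_n),\qquad G=K+(n+2)H-J,\qquad M=K+(n+2)H-I.$$
Thus $M-G=\sum e(E)E$. We use the same letters for the push-forwards to $Y$.

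\begin{lemma}\label{projection}
\begin{itemize}
\item[(i)] $G$ is effective, base point free, and has no component in common with $J$. Moreover $G-H$ is the smallest divisor whose space of sections contains all the functions $f_i/f_0$.
\item[(ii)] $|M|$ is base point free and is generically finite on every $E\in\cE$.
\item[(iii)] Let $\Lambda\subset H^0(G)$ be spanned by the functions $f_i/f_0$ and $z_lf_i/f_0$. Then $\Lambda$ is generically finite on every Gauss divisor $E\in\cE$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The $1$-jets of linear forms generate a vector bundle on $X$ which is an extension of $\cO_X(H)$ by $\widehat\Omega(H)$. It has rank $n+1$ and determinant $G-H$. The wedge product of the general sections $1,z_1,\dots,z_n$ has divisor $G-H$, and it contains no component of $J$ or of $H$. The $n+2$ general sections $1,z_0,\dots,z_n$ generate the bundle in codimension one. Since $\sum f_i\,dz_i=0$, their wedge products are, up to sign, the multiples of the first one by $f_i/f_0$ and by $\sum z_if_i/f_0$. This gives (i).

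(ii) By the vanishing theorems of Grauert-Riemenschneider and Kawamata-Viehweg, the sheaf $a_*\omega_X\otimes\cO(n+1)$ is $0$-regular, hence globally generated. So $|M|$ is free and defines the map from $X$ to $\PP(a_*\omega_X)$.

(iii) Choose a general point $\xi\in E$ before choosing the projection. Then the differentials of the $z_l$ at $a(\xi)$ are general, and $\xi\notin G$. A tangent vector to $E$ at $\xi$ killed by all the $dz_l$ is tangent to $\Phi$. The functions $f_i/f_0$ define on $\Phi$ the map in the definition of a Gauss divisor. So $\Lambda$ gives an immersion of $E$ at $\xi$.
\end{proof}

\section{Some properties of Frobenius thickenings}

In this section $k$ is algebraically closed of characteristic $p>0$, $X$ is a smooth $n$-fold over $k$, and $E$ is a prime divisor. Let $R=\cO_{X,E}$, with uniformizer $x$ and residue field $F=k(E)$. Fix $y_1,\dots,y_{n-1}\in R$ whose residues form a separating transcendence basis of $F$.

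Let $D^{(\alpha)}$, for $\alpha\in\NN^{n-1}$, be the Hasse derivatives of $F$ with respect to $y$, and consider the Taylor homomorphism
$$\theta:F\longrightarrow F[[\eta_1,\dots,\eta_{n-1}]],\qquad\theta(g)=\sum_\alpha D^{(\alpha)}g\,\eta^\alpha.$$
We order $\NN^{n-1}$ by degree and then lexicographically. For a $k$-subspace $T\subset F$, let $\Exp(T)$ be the set of lowest exponents of the non-zero elements in the $F$-span of $\theta(T)$.

\begin{lemma}\label{exp}
\begin{itemize}
\item[(i)] If $T$ has finite dimension, then $\#\Exp(T)=\dim T$.
\item[(ii)] $\Exp(T)+\Exp(T')\subset\Exp(TT')$.
\item[(iii)] If $T$ defines a separable, generically finite map on $E$, then $\Exp(T)$ contains $0,\one_1,\dots,\one_{n-1}$.
\item[(iv)] If $\alpha\in\Exp(T)$ and $\binom{\alpha}{\gamma}\not\equiv0\pmod p$, then $\gamma\in\Exp(T)$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $F\otimes_kF\longrightarrow F[[\eta]]$ is the completion of a noetherian domain along the diagonal. So it is injective, which gives (i). Parts (ii) and (iii) are clear.

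For (iv) we argue as in \cite{SV}. We have $\gamma\notin\Exp(T)$ if and only if $D^{(\gamma)}$ is, on $T$, an $F$-linear combination of the $D^{(\gamma')}$ with $\gamma'$ preceding $\gamma$. Apply $D^{(\alpha-\gamma)}$ to such a relation. We find that $\binom{\alpha}{\gamma}D^{(\alpha)}$ is a combination of derivatives preceding $D^{(\alpha)}$.
\end{proof}

\begin{definition}
A set $\Delta$ of pairs $(t,\alpha)\in\{0,\dots,p-1\}^{1+m}$ is a {\it Borel set} if it is stable under decreasing any coordinate, and $(t-1,\alpha+\one_i)\in\Delta$ whenever $(t,\alpha)\in\Delta$, $t\geq1$ and $\alpha_i\leq p-2$. We put $\tau(\Delta)=\sum_{(t,\alpha)\in\Delta}t$. In a ring with variables $w_0$ and $w=(w_1,\dots,w_m)$, we write $I_\Delta$ for the ideal spanned by the monomials $w_0^tw^\alpha$ with $(t,\alpha)\notin\Delta$.
\end{definition}

The following divisibility of generalized Wronskians is the key point.

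\begin{lemma}\label{wronskian}
Let $S$ be an $\mathbb F_p$-algebra and let $\Delta$ be a Borel set with $m=n$. Let $\Psi_0,\dots,\Psi_n\in S[w_0,w]$ have no constant term, and let $\mathsf J\in S$ be their Jacobian determinant at the origin. Take $\#\Delta$ elements of $S[\Psi_0,\dots,\Psi_n]$. Then their determinant in the monomial basis of $S[w_0,w]/I_\Delta$ is divisible by $\mathsf J^{\tau(\Delta)}$.
\end{lemma}

\begin{proof}
By multilinearity we may assume that the elements are monomials in $\Psi$. Then we may assume that the coefficients of the $\Psi_i$ are indeterminates over $\mathbb F_p$. Now $\mathsf J$ is a prime element of a polynomial ring, so we can replace $S$ by the localization at $(\mathsf J)$. The minor $\partial(\Psi_1,\dots,\Psi_n)/\partial(w_1,\dots,w_n)$ at the origin is then a unit.

Put $Q=S[[\Psi_1,\dots,\Psi_n]]$, so that $S[[w_0,w]]=Q[[w_0]]$. Let $v_i\in Q$ be defined by $v_i\equiv w_i\bmod w_0$. Then $Q=S[[v_1,\dots,v_n]]$. Write
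$$\Psi_0=q_0+q_1w_0+q_2w_0^2+\cdots,\qquad q_i\in Q,$$
and set $\psi=\Psi_0-q_0$. The constant term $q_1(0)$ is $\mathsf J$ times a unit. The image of $S[\Psi]$ modulo $I_\Delta$ lies in the $S$-span of the elements $\psi^tv^\alpha$.

We claim that $\psi^tv^\alpha\in I_\Delta$ if $(t,\alpha)\notin\Delta$. This is clear if $t\geq p$ or some $\alpha_i\geq p$, because the $p$-th power of a series without constant term lies in $I_\Delta$. Otherwise, $\psi^tv^\alpha$ is a sum of multiples of monomials $w_0^{t+|\gamma|}w^{\alpha-\gamma}$. If $(t+|\gamma|,\alpha-\gamma)$ were in $\Delta$, the Borel condition would give $(t,\alpha)\in\Delta$. This proves the claim.

So the image of $S[\Psi]$ lies in the span of the $\#\Delta$ elements $\psi^tv^\alpha$ with $(t,\alpha)\in\Delta$. Order the monomials first by $t$ and then by $|\alpha|$. The matrix of these elements is triangular, with diagonal entries $q_1(0)^t$.
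\end{proof}

Now fix $z_0,\dots,z_n\in R$ and integers $j\geq1$, $s_0\geq0$ and $0\leq e\leq j$ such that:
\begin{itemize}
\item $dz_1\wedge\dots\wedge dz_n$ is non-zero and has order $j$ along $E$;
\item $k[z_0,\dots,z_n]$ contains elements of every order $s\geq s_0$ along $E$.
\end{itemize}
The second condition is where birationality enters. In $\cK=k(X)[\epsilon]/(\epsilon^p)$ put
$$Z_0=z_0+\epsilon,\qquad Z_i=z_i\quad(i\geq1),\qquad\cA=R^p[Z_0,\dots,Z_n].$$
The functions $z_1,\dots,z_n$ are a $p$-basis of $k(X)$. Hence the monomials $Z^\gamma$ with $0\leq\gamma_i<p$ are a basis of $\cK$ over $k(X)^p$.

Let $\cA_t\subset R$ be the space of coefficients of $\epsilon^t$ in the elements of $\cA\cap\epsilon^t\cK$. It is a module over $k[z_0,\dots,z_n]$. Put
$$\cA_t^+=\cA_t+x^{pe}R.$$
For a $k$-subspace $T\subset k(X)$, let $T[s]\subset F$ be the space of residues of $x^{-s}T\cap R$. Define
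$$\sigma(t,\alpha)=\min\{s\,|\,\alpha\in\Exp(\cA_t[s])\},\qquad\sigma^+(t,\alpha)=\min\{\sigma(t,\alpha),pe\}.$$
Thus $\sigma^+$ is the analogue of $\sigma$ for $\cA_t^+$.

\begin{lemma}\label{conductor}
We have $x^{(p-1)j}R[\epsilon]\subset\cA$. In particular $\sigma\leq pj$.
\end{lemma}

\begin{proof}
Since $R[\epsilon]=R[Z_0]$, it is enough to show that every $g\in x^{(p-1)j}R$ lies in $R^p[z_1,\dots,z_n]$. Write $g=\sum c_\gamma^pz^\gamma$ in the $p$-basis, and put $dz=dz_1\wedge\dots\wedge dz_n$. The Cartier operator sends $g\prod z_i^{p-1-\gamma_i}dz$ to $c_\gamma\,dz$. The first form has order at least $pj$ along $E$, so the second has order at least $j$. Hence $c_\gamma\in R$.
\end{proof}

\begin{proposition}\label{average}
Let $D\subset\{0,\dots,p-1\}\times\NN^{n-1}$ be a finite set such that, for every $(t,\alpha)\in D$:
\begin{itemize}
\item[(a)] if $t\geq1$, then $(t-1,\alpha)$ and all the $(t-1,\alpha+\one_i)$ are in $D$;
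\item[(b)] if $p\nmid\alpha_i$, then $(t,\alpha-\one_i)\in D$.
\end{itemize}
Then
$$\sum_{(t,\alpha)\in D}\big(\sigma^+(t,\alpha)-te\big)\geq-s_0\,\#D.$$
\end{proposition}

\begin{proof}
By Lemma \ref{conductor} we have $\sigma^+\geq\frac ej\sigma$. So it suffices to prove
\begin{equation}\label{sum}
\sum_D(\sigma+s_0)\geq j\sum_Dt.
\end{equation}
Cut $D$ into pieces according to the integer parts of the $\alpha_i/p$, and reduce $\alpha$ modulo $p$ in each piece. By (a) and (b) we get Borel sets. By Lemma \ref{exp} (iv) this reduction does not increase $\sigma$. So we may assume that $D$ is a Borel set.

Extend scalars to the algebraic closure $\overline F$ and complete $X$ at the tautological point of $E(\overline F)$. This gives a homomorphism $R\longrightarrow\overline F[[x,\eta]]$ which induces $\theta$ modulo $x$. Put
$$\mathsf B=\overline F[[x]][\epsilon,\eta]/I_D,$$
and let $\mathsf A\subset\mathsf B$ be the $\overline F[[x^p]]$-subalgebra generated by $Z_0,\dots,Z_n$. It contains the image of $\cA$, and so it has finite codimension by Lemma \ref{conductor}. We bound this codimension in two ways.

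Let $(t,\alpha)\in D$ and $s\geq\sigma(t,\alpha)+s_0$. Multiplying by an element of $k[z]$, we see that $\alpha\in\Exp(\cA_t[s])$. Hence $\mathsf A$ contains an element with lowest monomial $\epsilon^tx^s\eta^\alpha$, where monomials are compared by $t$, then by $s$, then by $\alpha$. For large $s_1$, those with $s<s_1$ are independent modulo $x^{s_1}\mathsf B\subset\mathsf A$. Therefore
$$\dim\mathsf B/\mathsf A\leq\sum_D(\sigma+s_0).$$

On the other hand, $\mathsf B$ is free of rank $p\,\#D$ over $\overline F[[x^p]]$, and $\mathsf A$ has a basis of monomials in $Z$. The determinant of this basis has order $p\dim\mathsf B/\mathsf A$ in $x$. We compute it after base change to $S=\overline F[[x]]$. We have
$$\mathsf B\otimes_{\overline F[[x^p]]}S=S[\epsilon,\eta,\eta_n]/I_\Delta,\qquad\Delta=D\times\{0,\dots,p-1\},$$
where the element $x$ of $\mathsf B$ becomes $x+\eta_n$. The set $\Delta$ is a Borel set, with $\tau(\Delta)=p\sum_Dt$.

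Let $\Psi_i$ be the image of $Z_i$ without its constant term, represented by a Taylor polynomial of high degree. The Jacobian of $\Psi$ at the origin is $\partial(z_1,\dots,z_n)/\partial(y,x)$ evaluated at $\eta=0$. This is $x^j$ times a unit. Lemma \ref{wronskian} gives $\dim\mathsf B/\mathsf A\geq j\sum_Dt$, and (\ref{sum}) follows.
\end{proof}

Next we turn this average into a count. In the application, $\cG$ will come from all sections and $\cS$ from those allowed by the thickening. The sections which vanish enough will be those with $b\geq0$.

\begin{theorem}\label{count}
Let $\cS_{t,b}\subset\cG_{t,b}$, for $0\leq t<p$ and $b\in\mathbb Z$, be finite dimensional subspaces of $F$, with $\cS_{t,b}\subset\cA_t^+[b+te]$. Let $T_0,T_1\subset F$ define separable, generically finite maps on $E$. Assume that for some integer $c\geq1$, and for all $t\geq1$, $b$ and $s$,
$$T_0\,\cG_{t,b}\subset\cG_{t-1,b},\qquad T_1\,\cG_{t,b}\subset\cG_{t-1,b+c},\qquad T_1\,\cA_t^+[s]\subset\cA_{t-1}^+[s+c-e].$$
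Suppose that $|\alpha|\leq\nu$ for all $\alpha\in\Exp(\cS_{t,b})$ with $b<0$. Then
$$\sum_t\sum_{b<0}\dim\cS_{t,b}\leq\sum_t\sum_{b\geq0}\dim(\cG_{t,b}/\cS_{t,b})+(2c+s_0)\,p\,(\nu+p)^{n-1}.$$
\end{theorem}

\begin{proof}
Put $\beta(t,\alpha)=\sigma^+(t,\alpha)-te$. If $\alpha\in\Exp(\cS_{t,b})$, then $b\geq\beta(t,\alpha)$. We fix a residue class modulo $c$ and consider only values of $b$ in this class. Let $D$ be the set of pairs
$$(t,\alpha)=(t'-\delta,\alpha'+\gamma),\qquad\alpha'\in\Exp(\cS_{t',b'}),\quad b'<0,\quad\gamma\in\NN^{n-1},\quad|\gamma|\leq\delta\leq t'.$$
Then $\#D\leq p(\nu+p)^{n-1}$. Condition (a) of Proposition \ref{average} is clear. For (b), decrease $\gamma_i$ if it is positive, and otherwise apply Lemma \ref{exp} (iv) to $\alpha'$.

Take $(t,\alpha)\in D$ as above. Multiplying by $T_0^{\delta-l}T_1^l$ and using Lemma \ref{exp} (ii) and (iii), we get
$$\alpha\in\Exp(\cG_{t,b'+lc})\qquad\text{for }0\leq l\leq\delta.$$
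Multiplying $\cA_{t'}^+[b'+t'e]$ by $T_1^\delta$, we also get $\beta(t,\alpha)\leq b'+\delta c$. Since $b'<0$, every $b$ in our class with $0\leq b<\beta(t,\alpha)$ therefore satisfies
$$\alpha\in\Exp(\cG_{t,b})\setminus\Exp(\cS_{t,b}).$$
There are at least $\beta(t,\alpha)^+/c-1$ such values of $b$.

In the other direction, there are at most $\beta(t,\alpha)^-/c+1$ negative values of $b$ in our class with $\alpha\in\Exp(\cS_{t,b})$. Pairs outside $D$ have no such value. By Lemma \ref{exp} (i), the contribution of our class to the first sum exceeds its contribution to the second by at most
$$2\,\#D-\frac1c\sum_D\beta\leq\Big(2+\frac{s_0}c\Big)\#D,$$
where we used Proposition \ref{average}. Now add over the $c$ classes.
\end{proof}

\section{The sharp Severi inequality}

In this section we assume the Main Theorem and deduce the corollaries. Their proofs are not used in Section 5.

\begin{remark}\label{sharp}
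Let $\Theta$ be ample on an abelian variety of dimension $n+1$, let $V\in|m\Theta|$ be smooth, and let $L=l\Theta_{|V}$ with $l\geq m$. Then $K_V=m\Theta_{|V}$ and
$$L^n=l^nm\,\Theta^{n+1},\qquad(n+1)!\,h^0_a(L)=\big(l^{n+1}-(l-m)^{n+1}\big)\Theta^{n+1}.$$
So equality holds in both parts of the Main Theorem, and in Corollary C with $r=l/m$.
\end{remark}

\begin{proof}[Proof of Corollary A]
The map $Y_0\longrightarrow V$ is an isomorphism over the smooth locus. So every contracted $\omega$-divisor lies over an isolated singular point, and $V$ is Gauss regular.
\end{proof}

\begin{proof}[Proof of Corollary B]
We check Gauss regularity near a component $Z$ of positive dimension. There we can take $X={\rm Bl}_ZV$, which is smooth because its exceptional Cartier divisor $E$ is smooth. If the fibres $\Phi$ are finite, then $a$ is finite near $Z$, so $X=Y_0$ there and there is nothing to prove. Assume $\dim\Phi\geq1$. We have $\cO(-E)_{|\Phi}=\cO_\Phi(1)$ and $\omega_{X|\Phi}=\omega_\Phi(1)$.

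If $\omega_\Phi(1)$ is globally generated, put $c=0$. Otherwise $\Phi$ is a complete intersection and $\omega_\Phi(1)=\cO_\Phi(-c)$ with $c>0$. In both cases $a_*\omega_X=a_*\omega_X(-cE)$. The restriction of $\omega_X(-cE)$ to $\Phi$ is globally generated and has no higher cohomology. Moreover $R^1a_*\omega_X(-(c+1)E)=0$, because $-E$ is relatively ample. It follows that $\widehat\omega=\omega_X(-cE)$, so $X$ dominates $Y_0$ near $Z$. Hence the $\omega$-divisors with centre in $Z$ are among the components of $E$, and there are none if $c>0$.

Suppose $c=0$. Take coordinates $(u,w)$ on $A$ with $Z=\{w=0\}$, and coordinates $(u,x,y)$ on $X$ with $E=\{x=0\}$. Then $w=x\,\psi(u,x,y)$, where $\psi(u,0,\cdot)$ is an affine lift of a parametrization of $\Phi$. So $\widehat\Omega$ has the basis $du,\ dx,\ x\,dy$, and in $\widehat\Omega_{|E}$ we have
$$dw=\psi\,dx+\psi_y\,(x\,dy).$$
Thus the map in the definition of a Gauss divisor sends a point of $\Phi$ to the hyperplane tangent to $\Phi$ at that point which belongs to a general linear system of dimension $\dim\Phi+1$. This is generically an immersion if the conormal variety of $\Phi$ is generically finite over the dual variety.

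If it were not, biduality would show that a component of $\Phi$ is covered by lines. A general such line is free, so $\omega_\Phi(1)$ has negative degree on it. This contradicts global generation. Hence the components of $E$ are Gauss divisors.
\end{proof}

\begin{proof}[Proof of Corollary C]
For $0\leq u\leq1$ we have $L-uK_Y\preceq(1-\frac ur)L$. Therefore
$$n!\,h^0_a(L)\leq\vol(L)\int_0^1\Big(1-\frac ur\Big)^ndu=\vol(L)\,\frac{r^{n+1}-(r-1)^{n+1}}{(n+1)\,r^n}.$$
Sharpness was shown in Remark \ref{sharp}.
\end{proof}

\begin{remark}
If $X$ is of general type and $a$ is birational, then $\chi(\omega_X)\geq1$ (\cite{EL}). So a Gauss regular subvariety of general type of an abelian variety has volume at least $(n+1)!$, which is the volume of a smooth theta divisor.
\end{remark}

\section{Proof of Main Theorem}

We prove Theorem D first. In case (i) we take $Y=Y_0$. In both cases we use the notation of Lemma \ref{projection} and put
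$$L'=L+(n+2)H.$$
In case (i) we choose $L=K-I$, so that $L'=M$ and $h^0(Y,L)=p_g(X)$. It is enough to prove
\begin{equation}\label{goal}
n!\,h^0(Y,L)\leq\int_0^1\vol(L'-uM)\,du.
\end{equation}
Indeed, $M\sim M_Y+(n+2)H$ on $Y$, which gives (ii). In case (i) the integral is $\vol(M)/(n+1)$, and $M\leq K+(n+2)H$ on $X$.

Let $\Sigma\subset\overline V$ be the set of images of the divisors of $Y$ which are not Gauss divisors. In case (i) it is a finite set of isolated singular points, and in case (ii) it is empty. For $v\in\Sigma$ put $Y_v=Y\times_{\overline V}{\rm Spec}\,\cO_{\overline V,v}$, and let $\cE_v\subset\cE$ be the set of divisors mapped to $v$. No other member of $\cE$ meets $Y_v$. Let $\cE_0$ be the set of the remaining $E\in\cE$ with $e(E)>0$. They are Gauss divisors.

We make two more choices. For $E\in\cE$, write a uniformizer $x$ as a quotient of two polynomials in $z$. Their orders along $E$ are consecutive integers, which gives a number $s_0$ as in Section 3. For $v\in\Sigma$, choose polynomials in $z$ which vanish at $v$ and whose ratios define a projective embedding of $X$. Let $\Lambda_v$ be their span. Both choices are possible because $\CC(X)=\CC(z_0,\dots,z_n)$.

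\subsection{Reduction modulo $p$}

We spread out all these data, together with bases of $H^0(Y,L)$ and $H^0(X,M)$, over a finitely generated subring of $\CC$. After localizing it, the following are the same on all geometric fibres: smoothness, normality and irreducibility; the divisors of the chosen functions and forms; the linear independence of the chosen sections; birationality; and the non-vanishing of the Jacobians which express generic finiteness. In particular these generically finite maps stay separable. The characteristic $p$ of a closed fibre can be arbitrarily large. All the constants $C$ below are independent of the closed fibre.

\begin{lemma}\label{uniform}
After a suitable choice of the model, the following hold on every geometric closed fibre $X_k$, for all $m\geq1$.
\begin{itemize}
\item[(i)] $h^1(X_k,mG)\leq Cm^{n-1}$.
\item[(ii)] $h^0(X_k,mD)\leq(\vol(D)+\varepsilon)\,m^n/n!+Cm^{n-1}$, where the $\QQ$-divisor $D$ on $X$ and $\varepsilon>0$ are given in advance.
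\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $G$ is free, each $\bigoplus_{m\geq0}H^i(mG)$ on the model is a finitely generated module over a polynomial ring. By generic freeness, after one localization all these groups commute with base change. In characteristic zero the bound holds because $G$ is nef (\cite{L}, Theorem 1.4.40).

(ii) Adding a small effective ample divisor, we may assume that $D$ is big. There are Fujita approximations $\mu^*D=P+N$ on smooth models, with $P$ ample and $N$ effective, such that $P^n$ tends to $\vol(D)$ and $P^{n-1}N$ tends to $0$ (\cite{BDPP}, Theorem 4.1). Choose one with
$$\frac{(\mu^*D\cdot P^{n-1})^n}{(P^n)^{n-1}}\leq\vol(D)+\varepsilon.$$
Scale $P$ so that it is very ample, and spread out a flag of smooth complete intersections in $|P|$, ending in a point. The flag valuation $(\nu_1,\dots,\nu_n)\in\NN^n$ of a section of $m\mu^*D$ satisfies
$$(\nu_1+\dots+\nu_{n-1})P^n+\nu_n\leq m\,\mu^*D\cdot P^{n-1},$$
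as we see by taking degrees on the curve of the flag. The number of values is $h^0(X_k,mD)$. Counting the lattice points of this simplex gives the bound.
\end{proof}

In the next two subsections we work on a geometric closed fibre, over a field $k$ of characteristic $p$, and we keep the same notation. Let $h$ be the value of $h^0(Y,L)$ in characteristic zero.

\subsection{Sections on the thickening}\label{levels}

Let $g_1,\dots,g_h\in H^0(Y,L)$ be independent, and let $U\subset\cK$ be the $k$-span of the elements $g_l^pZ^\gamma$ with $0\leq\gamma_i<p$. Since the $Z^\gamma$ are a basis over $k(X)^p$, we have $\dim U=p^{n+1}h$. Let $W_t\subset k(X)$ be the space of coefficients of $\epsilon^t$ in $U\cap\epsilon^t\cK$. Then
\begin{equation}\label{total}
\sum_{t=0}^{p-1}\dim W_t=p^{n+1}h.
\end{equation}

We have $\cK=k(X)^p[Z]/(Z_i^p-z_i^p)$, so the derivations $\partial_i=\partial/\partial Z_i$ act on $\cK$. They preserve $U$, and they preserve the ring $\cA$ attached to each $E\in\cE$. From $f(Z)\equiv f_0\,\epsilon\bmod\epsilon^2$ we obtain $\partial_i\epsilon\equiv f_i/f_0\bmod\epsilon$. Hence, for $1\leq t<p$,
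\begin{equation}\label{moves}
\frac{f_i}{f_0}\,W_t\subset W_{t-1},\qquad\frac{f_i}{f_0}\,\cA_t\subset\cA_{t-1}.
\end{equation}

The monomials $Z^\gamma$ have degree at most $(n+1)p$, so $W_0\subset H^0(Y,pL'-pH)$. By (\ref{moves}) we have $(f_i/f_0)^tW_t\subset W_0$ for all $i$. Lemma \ref{projection} (i) then gives
\begin{equation}\label{poles}
W_t\subset H^0\big(Y,pL'-pH-t(G-H)\big)\subset H^0(Y,pL'-tG).
\end{equation}

For $E\in\cE$ we apply Section 3 with $j=j(E)$ and $e=e(E)$. Put $\lambda=\ord_EL'$. Since $x^{p\lambda}U\subset\cA$, every $w\in W_t$ satisfies
\begin{equation}\label{lattice}
x^{p\lambda}w\in\cA_t^+.
\end{equation}

\subsection{From $G$ to $M$}

We want to replace $G$ by $M$ in (\ref{poles}). We do this for the total dimension, and not for each $W_t$. There are two situations, which we treat together:
\begin{itemize}
\item {\it Global:} $Y'=Y$, $\cE'=\cE_0$ and $\Lambda'=\Lambda$.
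\item {\it Local:} $Y'=Y_v$, $\cE'=\cE_v$ and $\Lambda'=\Lambda_v$, for some $v\in\Sigma$.
\end{itemize}
Put $P_t=H^0(Y',pL'-tM)$. Let $S_t$ be the space of rational functions which satisfy (\ref{lattice}) for all $E\in\cE'$, and which are sections of $pL'-tM$ along every other prime divisor of $Y'$. Since $M$ is effective, both spaces lie in $H^0(Y',pL')$.

\begin{proposition}\label{exchange}
$\displaystyle\sum_t\dim\frac{S_t}{S_t\cap P_t}\leq\sum_t\dim\frac{P_t}{S_t\cap P_t}+Cp^n$.
\end{proposition}

\begin{proof}
We may assume that $\cE'$ is not empty. For $E\in\cE'$ let $m_E$ be the minimal order along $E$ of an element of $\Lambda'$. It is $0$ in the global situation and positive in the local one. Put
$$c_E=e(E)+m_E\geq1,\qquad B=\sum_{E\in\cE'}c_EE.$$
Then $\Lambda'\subset H^0(Y',M-B)$. By (\ref{moves}), including the case $i=0$, we also have $\Lambda'\cA_t^+\subset\cA_{t-1}^+$ for every $E\in\cE'$.

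Choose divisors $B_m$, for $m\in\mathbb Z$, such that $B_0=0$, each $B_{m+1}-B_m$ is a member of $\cE'$, and $B_{m+l}=B_m+B$ for $l=\sum c_E$. Consider the decreasing filtration
$$P_t^m=H^0(Y',pL'-tM-B_m).$$
We have $P_t^0=P_t$. Moreover $S_t\subset P_t^m$ for $m\ll0$, and $P_t^m\subset S_t$ for $m\gg0$.

Fix $E\in\cE'$. The indices $m$ with $B_{m+1}-B_m=E$ correspond bijectively to the integers $b=\ord_EB_m$. For such $m$, the map
$$w\longmapsto(x^{p\lambda-te-b}\,w)_{|E}$$
identifies $P_t^m/P_t^{m+1}$ with a subspace $\cG_{t,b}\subset k(E)$. It has finite dimension because $E$ is proper. Let $\cS_{t,b}$ be the image of $S_t\cap P_t^m$. It is contained in $\cA_t^+[b+te]$.

Put $T_0=H^0(X,M)[-e]$ and $T_1=\Lambda'[m_E]$. They define separable, generically finite maps on $E$, by Lemma \ref{projection} and the choice of $\Lambda_v$. Since
$$H^0(X,M)\,P_t^m\subset P_{t-1}^m,\qquad\Lambda'P_t^m\subset P_{t-1}^{m+l},$$
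the three inclusions in Theorem \ref{count} hold with $c=c_E$.

It remains to bound $\nu$. If $b<0$ and $\cS_{t,b}\neq0$, then $-pe\leq b<0$. Near $E$, the poles on $X$ of the elements of $S_t$ are bounded by $p\,\pi^*L'$. So $\cS_{t,b}\subset H^0(E,pN)$ for a fixed very ample divisor $N$ on the smooth variety $E$. A non-zero section of $pN$ has multiplicity at most $pN^{n-1}$ at any geometric point. Hence we can take $\nu\leq Cp$.

Apply Theorem \ref{count} and add over $E\in\cE'$. The indices with $b<0$ are those with $m<0$, and they account for $S_t/(S_t\cap P_t)$. The others account for $P_t/(S_t\cap P_t)$.
\end{proof}

From now on $S_t$ and $P_t$ denote the global spaces, and $S_{t,v}$ and $P_{t,v}$ the local ones.

\begin{proposition}\label{isolated}
$\sum_t\dim W_t\leq\sum_t\dim S_t+Cp^n$.
\end{proposition}

\begin{proof}
If $\Sigma$ is empty, then $W_t\subset S_t$ by (\ref{poles}) and (\ref{lattice}). So assume that we are in case (i), where $L'=M$ and $\lambda=e(E)$.

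Let $\cN_t$ be the direct image on $\overline V$ of $\cO_X((p-t)G)$. The divisor $G$ contains no $E\in\cE$, and $x^{pe}R\subset\cA_t^+$. So the local sections of $\cN_t$ satisfy (\ref{lattice}). They are also sections of $(p-t)M$. In particular the stalk $N_{t,v}$ of $\cN_t$ lies in $S_{t,v}\cap P_{t,v}$. It has finite codimension in $P_{t,v}$, because $G=M$ over a punctured neighbourhood of $v$.

Let $S_t^0\subset S_t$ consist of the elements which lie in $N_{t,v}$ for all $v\in\Sigma$. By (\ref{poles}) and (\ref{lattice}) there is a map $W_t\longrightarrow\bigoplus_vS_{t,v}/N_{t,v}$ with kernel contained in $S_t^0$. Hence
$$\dim W_t\leq\dim S_t^0+\sum_v\dim S_{t,v}/N_{t,v}.$$

Now let $\cN_t'\supset\cN_t$ be the sheaf with stalk $P_{t,v}$ at each $v\in\Sigma$, and equal to $\cN_t$ elsewhere. Its global sections lie in $S_t$. Their image in $\bigoplus_vP_{t,v}/N_{t,v}$ has codimension at most
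$$h^1(\overline V,\cN_t)\leq h^1(X,(p-t)G)\leq Cp^{n-1},$$
by Lemma \ref{uniform} (i). Therefore
$$\dim S_t\geq\dim S_t^0+\sum_v\dim P_{t,v}/N_{t,v}-Cp^{n-1}.$$
Subtract, add over $t$, and apply Proposition \ref{exchange} at each $v$.
\end{proof}

By (\ref{total}), Proposition \ref{isolated} and the global case of Proposition \ref{exchange},
$$p^{n+1}h\leq\sum_{t=0}^{p-1}h^0(Y,pL'-tM)+Cp^n.$$
Fix an integer $l\geq1$ and $\varepsilon>0$. Choose the model so that Lemma \ref{uniform} (ii) applies to the divisors $\pi^*(L'-\frac ilM)$ for $0\leq i<l$. Since $M$ is effective, for $t\geq ip/l$ we have $h^0(Y,pL'-tM)\leq h^0(Y,p(L'-\frac ilM))$. Divide by $p^{n+1}$ and let $p$ tend to infinity. We obtain
$$n!\,h\leq\varepsilon+\frac1l\sum_{i=0}^{l-1}\vol\Big(L'-\frac ilM\Big),$$
where the volumes are computed in characteristic zero. Letting $l\to\infty$ and $\varepsilon\to0$ gives (\ref{goal}). This proves Theorem D.

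\subsection{The covering trick}\label{covering}

We return to $a:X\longrightarrow A$ over $\CC$ and follow \cite{P}. Let $q=\dim A$ and let $\Theta$ be very ample on $A$. Base change by multiplication by $d$ gives an \'etale cover $\mu:X_d\longrightarrow X$ of degree $d^{2q}$ and a map $a_d:X_d\longrightarrow A$. We have
$$a_d^*\Theta\equiv\frac1{d^2}\,\mu^*a^*\Theta,\qquad h^0(X_d,\omega_{X_d})=\sum_{\alpha\in\widehat A[d]}h^0(X,\omega_X\otimes a^*\alpha)\geq d^{2q}\,h^0_a(\omega_X).$$
By generic vanishing (\cite{GL}), $h^0_a(\omega_X)=\chi(\omega_X)$.

Each connected component of $X_d$ is birational onto its image, and this image is Gauss regular if $V$ is. Apply Theorem D (i) to each component, with the embedding given by $\Theta$, and add. After dividing by $d^{2q}$ we get
$$(n+1)!\,\chi(\omega_X)\leq\vol\Big(K_X+\frac{n+2}{d^2}\,a^*\Theta\Big).$$
In the same way, Theorem D (ii) applied to the base change of $Y$ gives
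$$n!\,h^0_a(L)\leq\int_0^1\vol\Big(L-uM_Y+(1-u)\frac{n+2}{d^2}\,a^*\Theta\Big)\,du.$$
Let $d$ tend to infinity. The Main Theorem follows from the continuity of the volume. \qed

\begin{remark}\label{open}
Gauss regularity is needed only to supply the system $\Lambda'$ in Proposition \ref{exchange}. Locally on $V$ such a system always exists, and at an isolated singular point the local statement is enough. Along a centre of positive dimension we need a global system, and the only one at our disposal comes from the Gauss map.
\end{remark}

\end{document}
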